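\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Coulomb frames and bi-Lipschitz coordinates under scale-invariant curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Surfaces with small total absolute curvature have bi-Lipschitz coordinates, by work of Toro, M\"uller--\v{S}ver\'ak, Fu and Bonk--Lang. We prove the corresponding statement in every dimension $n\geq3$: a noncollapsed Riemannian manifold whose curvature has $L^{n/2}$ norm at most $\eps$, with $\eps$ small, has $(1+C\eps)$-bi-Lipschitz coordinates of a definite size. Smallness in the Morrey space $\mathrm{L}^{m,n-2m}$ suffices if $m>(n-1)/2$, and this range is optimal among exponents $m>1$. As a consequence, the graph of every $W^{2,n}$ function on $\R^n$ is a Lipschitz manifold. The proof rests on the continuity of the transition maps between Coulomb gauges, applied to the Levi-Civita connection. We also show that a small $\mathrm{BMO}$ norm of the unit normal is not enough, which answers a question of Semmes in the negative.
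\end{abstract}

\textbf{Keywords:} Bi-Lipschitz parametrization, Coulomb gauges, Morrey spaces, Integral curvature bounds, Chord-arc surfaces.\smallskip

\textbf{MSC codes:} 53C21, 53C07, 30L05, 28A75.
\tableofcontents

\section{Introduction and main results}
Unless a statement says otherwise, the following conventions are in force.
\begin{itemize}
\item $n\geq3$ is an integer and $m$ is a real number with $\frac{n-1}{2}<m\leq\frac n2$.
\item $(M,g)$ is a smooth connected Riemannian $n$-manifold without boundary, with curvature tensor $\Rm$ and open geodesic balls $B(x,r)$.
\item For an open subset $U$ of a Riemannian manifold, the norm of the Morrey space $\mathrm{L}^{p,n-2m}(U)$ is written
\[
[f]_{p,U}:=\sup_{x\in U,\ r>0}\Big(r^{2m-n}\int_{B(x,r)\cap U}|f|^p\Big)^{1/p}.
\]
\end{itemize}
When $m=n/2$ this is the $L^p$ norm. The quantity $[\Rm]_{m,U}$ does not change when $g$ is rescaled.

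\subsection{Metrics with bounds on critical curvature integrals}
Toro \cite{Toro94} discovered that the graph of a function in $W^{2,2}(\R^2)$ has local bi-Lipschitz parametrizations, although the gradient of the function may be unbounded near every point. M\"uller and \v{S}ver\'ak \cite{MS} showed that conformal coordinates provide such parametrizations for surfaces with second fundamental form $\II$ in $L^2$, and H\'elein \cite{Helein} recast their argument in terms of Coulomb frames. Fu \cite{Fu} and Bonk--Lang \cite{BL} proved intrinsic versions. In particular, a complete plane with small $\int|K|$ is bi-Lipschitz to $\R^2$.

In dimension $n$ the scale-invariant integrals are $\int|\Rm|^{n/2}$ and $\int|\II|^n$. This leads to two questions which, to the best of our knowledge, have remained open for every $n\geq3$.

\begin{question}\label{q1}
Does a noncollapsed ball on which $\int|\Rm|^{n/2}$ is small have bi-Lipschitz coordinates with a uniform constant?
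\end{question}
\begin{question}\label{q2}
Is the graph of a function in $W^{2,n}(\R^n)$ locally bi-Lipschitz to $\R^n$?
\end{question}

\subsection{Coordinates without continuity}
If the curvature is controlled in $L^p$ with $p>n/2$, one can use harmonic coordinates, because $W^{2,p}$ embeds into $C^0$ (see Anderson \cite{Anderson} for the method). At $p=n/2$ the embedding fails, and conformal coordinates are not available. Geometric flows still determine the diffeomorphism type under critical smallness assumptions; see Streets \cite{Streets}, Chen--Wei--Ye \cite{CWY} and Chan--Huang--Lee \cite{CHL}. But the speed of these flows is only bounded by a multiple of $1/t$, which gives no bi-Lipschitz control of the initial metric.

The known bi-Lipschitz results in higher dimensions need additional structure. The criteria of Toro \cite{Toro95} and David--Toro \cite{DT} ask that the \emph{squares} of suitable flatness numbers be summable over the scales, whereas $\II\in L^n$ corresponds to summability of the $n$-th powers. Martino and Rivi\`ere \cite{MaRi} construct harmonic coordinates for even $n$ when $\II$ is small in $W^{n/2-1,2}$, a proper subspace of $L^n$. Bonk, Heinonen and Saksman \cite{BHS} treat conformally flat metrics with small total $Q$-curvature. Heinonen--Sullivan \cite{HS} and Heinonen--Keith \cite{HK} start from a coframe whose exterior derivative is bounded.

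A weaker scale-invariant condition was introduced by Semmes \cite{Semmes}. Let $S\subset\R^{n+1}$ be a hypersurface with unit normal $\nu$. Write $\bB(x,r)$ for the open balls of $\R^{n+1}$ and $\nu_{x,r}$ for the mean of $\nu$ over $S\cap\bB(x,r)$, and set
\[
\gamma(S):=\sup_{x\in S,\ r>0}\Big(\fint_{S\cap\bB(x,r)}|\nu-\nu_{x,r}|+\sup_{y\in S\cap\bB(x,r)}\frac{|\langle y-x,\nu_{x,r}\rangle|}{r}\Big).
\]
If $\gamma(S)$ is small, $S$ is called a \emph{chord-arc surface with small constant}. Semmes raised the following question (see also \cite{DT}).

\begin{question}\label{q3}
Do chord-arc surfaces with small constant have bi-Lipschitz parametrizations with a uniform constant?
\end{question}

\subsection{Main results}
We answer Questions \ref{q1} and \ref{q2} affirmatively and Question \ref{q3} negatively. Question \ref{q1} is the case $m=n/2$ of our first theorem.

\begin{theorem}\label{main}
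For every $v>0$ there are $\eps_0,c>0$, depending only on $n,m,v$, such that the following holds for $0<\eps\leq\eps_0$, with $C=C(n,m)$.
\begin{enumerate}[(i)]
\item Suppose that $B(x_0,R)\subset M$ has compact closure, that
\begin{equation}\label{noncollapse}
\vol B(x,r)\geq vr^n\qquad\text{whenever } d(x,x_0)+r\leq R,
\end{equation}
and that $[\Rm]_{m,B(x_0,R)}\leq\eps$. Then there is a smooth diffeomorphism $F$ of $B(x_0,cR)$ onto an open subset of $\R^n$ such that
\[
e^{-C\eps}d(x,y)\leq|F(x)-F(y)|\leq e^{C\eps}d(x,y)\qquad\text{for all }x,y\in B(x_0,cR).
\]
\item If $M$ is complete, all its balls satisfy $\vol B(x,r)\geq vr^n$, and $[\Rm]_{m,M}\leq\eps$, then $M$ is $e^{C\eps}$-bi-Lipschitz homeomorphic to $\R^n$.
\end{enumerate}
\end{theorem}

We assume no pointwise curvature bound, no Sobolev inequality, no upper volume bound and nothing about the topology. Flat cylinders show that \eqref{noncollapse} cannot be dropped. For submanifolds it holds automatically, and the conclusion is also true for the ambient distance.

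\begin{theorem}\label{immersions}
There are $\eps_0,c,C>0$, depending only on $n,m,N$, with the following property. Let $\Phi:M\to\R^N$ be a smooth isometric immersion and let $0<\eps\leq\eps_0$.
\begin{enumerate}[(i)]
\item If $B(x_0,R)$ has compact closure and $[\II]_{2m,B(x_0,R)}\leq\eps$, then there is a smooth embedding $\phi$ of the ball $\{|z|<cR\}\subset\R^n$ into $M$, with $\phi(0)=x_0$, such that both $\phi$ and $\Phi\circ\phi$ are $e^{C\eps^2}$-bi-Lipschitz.
\item If $M$ is complete and $[\II]_{2m,M}\leq\eps$, then $\Phi$ is an embedding and $\Phi(M)$ is an $e^{C\eps^2}$-bi-Lipschitz image of $\R^n$.
\end{enumerate}
\end{theorem}

These estimates pass to nonsmooth limits. This gives Toro's theorem in all dimensions.

\begin{theorem}\label{graphs}
Let $U\subset\R^n$ be open and let $u\in W^{2,n}_{\mathrm{loc}}(U;\R)$. For every $L>1$, each point of the graph of $u$ has a neighborhood in the graph which is an $L$-bi-Lipschitz image of a ball of $\R^n$. The same is true if $u\in W^{2,2m}_{\mathrm{loc}}(U;\R)$ and $[D^2u]_{2m,B(x,r)}\to0$ as $r\to0$ for every $x\in U$.
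\end{theorem}

For $n=3$, Theorem \ref{main} covers every $m\in(1,3/2]$. For $n\geq4$ the lower bound on $m$ is necessary.

\begin{theorem}\label{sharp}
Let $n\geq4$ and $1<m\leq\frac{n-1}{2}$. There is $v=v(n)>0$ such that for all $\eps>0$ and $L>1$ there is a complete smooth metric on $\R^n$ with $\vol B(x,r)\geq vr^n$ for all balls and $[\Rm]_{m,\R^n}\leq\eps$, whose ball $B(0,1)$ has no $L$-bi-Lipschitz map into Euclidean $\R^n$.
\end{theorem}

Our last result answers Question \ref{q3}.

\begin{theorem}\label{semmes}
Let $n\geq2$ and $\eps>0$.
\begin{enumerate}[(i)]
\item For every $L>1$ there is a smoothly embedded copy $S$ of $\R^n$ in $\R^{n+1}$, equal to a hyperplane outside a compact set, such that $\gamma(S)\leq\eps$ and $S$ is not $L$-bi-Lipschitz to $\R^n$.
\item There is a hypersurface $S$, smooth outside one point, such that $\gamma(S)\leq\eps$ and no neighborhood of that point in $S$ is bi-Lipschitz to an open subset of $\R^n$.
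\end{enumerate}
\end{theorem}

We do not decide whether Theorem \ref{immersions} holds for some exponents $2m\leq n-1$.

\subsection{Coulomb frames and rigidity of the transition maps}
Our starting point is an idea from gauge theory. Sil \cite{Sil} proved that the transition maps between Coulomb gauges are H\"older continuous as soon as the connection forms are small in the scale-invariant Morrey norm. The reason is that these maps solve an elliptic system with a small critical drift. In the critical dimension, continuity goes back to Taubes \cite{Taubes} and Rivi\`ere \cite{Riviere}.

We apply this to the Levi-Civita connection. A Coulomb coframe $\theta$ has $d\theta$ small in $\mathrm{L}^{2m,n-2m}$, and for $2m>n-1$ this yields a map $F$ with $dF$ \emph{uniformly} close to $\theta$. For $2m=n$ that step is a theorem of Bourgain and Brezis \cite{BB}. The plan of integrating a coframe is that of \cite{HS,HK}.

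This construction only works inside a bi-Lipschitz chart that is already given, and it produces a better chart on a smaller ball. To gain size, charts have to be glued. Almost isometric charts cannot in general be glued by averaging, because their transition maps can spiral. The continuity of Coulomb transition maps rules this out: \emph{our charts differ from each other by maps that are $C^1$-close to rigid motions}. A blow-up argument in the manner of \cite{Anderson} then completes the proof.

The proof of Theorem \ref{semmes} is independent of the rest. Its mechanism is due to Bishop \cite{Bishop}, who used carpets with very small holes to construct an $A_1$ weight that is not comparable to a quasiconformal Jacobian, and a surface in $\R^3$ that is not bi-Lipschitz to the plane. We combine it with corrugations of small slope, in the spirit of Nash \cite{Nash}, to keep $\gamma(S)$ small.

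\subsection{Organization of the article}
Section \ref{prelim} fixes notation and recalls the inequalities we use. Section \ref{prep} contains the estimates for Coulomb frames, the construction of bounded primitives and two lemmas on paths. Coulomb charts are introduced in Section \ref{charts}. The five theorems are proved in Section \ref{proofs}.

\section{Notations and preliminaries}\label{prelim}
We write $g_0$ for the Euclidean metric, $B_r$ for the Euclidean ball of radius $r$ about $0\in\R^n$, and $\ell(\sigma)$ for the length of a path $\sigma$. The set $U$ is omitted from $[f]_{p,U}$ when it is clear. Constants $C,c>0$ depend only on $n$ and $m$ unless we say otherwise, and may change from line to line.

\subsection{Inequalities in Morrey spaces}
Let $I_1f=|\cdot|^{1-n}*f$. Our assumptions give $2<2m\leq n$.

\begin{proposition}\label{tools}
The following hold on $\R^n$.
\begin{enumerate}[(i)]
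\item \textup{(Adams \cite{Adams})} $[I_1f]_{2m}\leq C[f]_m$.
\item \textup{(See \cite{CF87})} Calder\'on--Zygmund operators are bounded for the norm $[\,\cdot\,]_{2m}$.
\item \textup{(Fefferman--Phong inequality \cite{Fefferman,CF90})} For $1<s<2m$,
\[
\|V\,I_1f\|_{L^s}\leq C_s[V]_{2m}\|f\|_{L^s}.
\]
\end{enumerate}
\end{proposition}

Taking $s=2$ in (iii), and dualizing the case $s=2n/(2n-1)$, we obtain
\begin{equation}\label{FP}
\|V\xi\|_{L^2}\leq C[V]_{2m}\|\xi\|_{W^{1,2}},\qquad \|I_1(Vf)\|_{L^{2n}}\leq C[V]_{2m}\|f\|_{L^{2n}}.
\end{equation}
By a partition of unity, these estimates carry over to a fixed closed manifold. There $I_1$ may be replaced by any pseudodifferential operator of order $-1$, and (ii) applies to operators of order $0$.

\subsection{Orthonormal coframes}
An orthonormal coframe is a column $\theta=(\theta^i)$ of smooth $1$-forms with $g=\sum(\theta^i)^2$. Its Levi-Civita connection form $\omega$ takes values in $\mathfrak{so}(n)$ and satisfies
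\begin{equation}\label{structure}
d\theta=-\omega\wedge\theta,\qquad |\Omega_\omega|\leq C|\Rm|,\quad\text{where }\Omega_\omega:=d\omega+\omega\wedge\omega .
\end{equation}
For an $O(n)$-valued map $h$, the coframe $h^{-1}\theta$ has connection form $\omega^h=h^{-1}dh+h^{-1}\omega h$. We call $\theta$ a \emph{Coulomb coframe} if $d^*_g\omega=0$. This condition and the number $[\omega]_{2m}$ are preserved by rescaling and by constant orthogonal transformations.

\subsection{Almost isometric charts}
\begin{definition}
Let $0<\delta\leq1/100$. A \emph{$\delta$-chart of radius $r$ at $x$} is a smooth embedding $\phi:B_r\to M$ with $\phi(0)=x$ and $e^{-2\delta}g_0\leq\phi^*g\leq e^{2\delta}g_0$.
\end{definition}

\begin{lemma}\label{inversion}
Let $0<\delta\leq1/100$.
\begin{enumerate}[(i)]
\item A $\delta$-chart $\phi$ of radius $r$ at $x$ satisfies $\phi(B_s)\supset B(x,e^{-\delta}s)$ for $s\leq r$, and it is $e^\delta$-bi-Lipschitz on $B_{r/4}$ for the distance of $M$.
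\item Let $B(x,r)$ have compact closure. Let $F:B(x,r)\to\R^n$ be smooth, with $F(x)=0$ and $e^{-2\delta}g\leq F^*g_0\leq e^{2\delta}g$. Then there is a $\delta$-chart $\phi$ of radius $e^{-\delta}r$ at $x$ with $F\circ\phi=\mathrm{id}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A path from $\phi(z)$, $|z|<s$, that leaves $\phi(B_s)$ has length at least $e^{-\delta}(s-|z|)$. This gives both claims of (i). For (ii), let $\exp_x$ be the exponential map of the flat metric $F^*g_0$. Its geodesics from $x$ of any given length less than $e^{-\delta}r$ stay in a compact subset of $B(x,r)$. So $\exp_x$ is defined on the ball of radius $e^{-\delta}r$. Since $F\circ\exp_x=dF_x$, the map $\phi=\exp_x\circ(dF_x)^{-1}$ has the required properties.
\end{proof}

\section{Preparatory results}\label{prep}
\subsection{Coulomb coframes}
In this subsection $g$ is a smooth metric on a Euclidean ball with
\begin{equation}\label{close}
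e^{-2\delta_0}g_0\leq g\leq e^{2\delta_0}g_0 ,
\end{equation}
and Morrey norms on the ball are Euclidean. The constants $\delta_0,\eps_1\in(0,1/100)$ depend only on $n,m$. They are fixed by the next two proofs.

Coframes coming from different charts will have to be compared, so the Coulomb condition must be imposed with respect to $g$. Apart from the curvature, \eqref{close} is our only quantitative information on $g$. The Euclidean results therefore cannot simply be quoted, and we give proofs.

\subsubsection{Existence}
We follow Uhlenbeck's continuity method \cite{Uhlenbeck}. For its Euclidean Morrey versions see \cite{MeRi,TT,Sil}.

\begin{proposition}\label{existence}
Let $g$ satisfy \eqref{close} on $B_2$, and let $[\Rm]_{m,B_2}\leq\eps$ with $0<\eps\leq\eps_1$. Then $B_1$ carries a smooth Coulomb coframe with $[\omega]_{2m,B_1}\leq C\eps$.
\end{proposition}
\begin{proof}
\textbf{Step 1: Transfer to a sphere.} Identify the closed upper hemisphere of $\Sp^n$ with $\overline{B_{3/2}}$. Fix a smooth metric $g_{\Sp}$ on $\Sp^n$ that equals $g_0$ on $B_{5/4}$. Using a cutoff function, choose a smooth metric $\tilde g$ on $\Sp^n$ with $\tilde g=g$ on $B_1$ and $e^{-2\delta_0}g_{\Sp}\leq\tilde g\leq e^{2\delta_0}g_{\Sp}$.

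Let $A$ be the connection form of some smooth orthonormal coframe on $B_2$. The map $\Sp^n\to\overline{B_{3/2}}$ that folds the lower hemisphere onto the upper one is bi-Lipschitz on each hemisphere. Smoothing it in a thin band $E$ around the equator, we get a smooth map $\pi:\Sp^n\to\overline{B_{3/2}}$ with $|d\pi|\leq C$. Put $A_t=(t\pi)^*A$ for $0\leq t\leq1$. By scale invariance,
\[
[\Omega_{A_t}]_{m}\leq C\eps+C|E|^{2/n}\sup_{B_{3/2}}|\Omega_A| .
\]
We take $E$ so thin that this is at most $C\eps$ for all $t$.\smallskip

\noindent\textbf{Step 2: A priori estimates.} Suppose that $h:\Sp^n\to SO(n)$ is smooth and that $\omega=A_t^h$ satisfies $d^*_{\tilde g}\omega=0$. Let $d^*$ and $G$ denote the codifferential and the Green operator of $g_{\Sp}$. The Coulomb condition reads $d^*(\mathsf a\omega)=0$, for an endomorphism field $\mathsf a$ with $|\mathsf a-1|\leq C\delta_0$. There are no nonzero harmonic $1$-forms on $\Sp^n$, so
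\[
\omega=Gd^*(\Omega_\omega-\omega\wedge\omega)+Gdd^*\big((1-\mathsf a)\omega\big).
\]
Since $|\Omega_\omega|=|\Omega_{A_t}|$, Proposition \ref{tools} and \eqref{FP} give, for $\delta_0$ small,
\begin{align}
[\omega]_{2m}&\leq C_1\eps+C_1[\omega]_{2m}^2,\label{apriori1}\\
\|\omega\|_{L^{2n}}&\leq C\|\Omega_{A_t}\|_{L^\infty}+C[\omega]_{2m}\|\omega\|_{L^{2n}}.\label{apriori2}
\end{align}
If $\eps_1$ is small, \eqref{apriori1} improves the bound $[\omega]_{2m}\leq4C_1\eps$ to $[\omega]_{2m}\leq2C_1\eps$.\smallskip

\noindent\textbf{Step 3: Continuity method.} Let $\mathcal T$ be the set of $t\in[0,1]$ for which there is an $h$ as in Step 2 with $[\omega]_{2m}\leq2C_1\eps$. It contains $0$, because $A_0=0$.

For $t\in\mathcal T$, \eqref{apriori2} bounds $\omega$ in $L^{2n}$ independently of $t$. The equations
\[
d\omega=h^{-1}\Omega_{A_t}h-\omega\wedge\omega,\qquad d^*_{\tilde g}\omega=0,\qquad dh=h\omega-A_th
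\]
then bound $\omega$ in $W^{1,n}$, next in every $W^{1,p}$, and by iteration $\omega$ and $h$ in every $C^k$. These bounds depend on $A$, $\pi$ and $\tilde g$, but not on $t$. Hence $\mathcal T$ is closed.

To see that it is open, fix $t\in\mathcal T$ and consider the map $(t',\xi)\mapsto d^*_{\tilde g}(A_{t'}^{he^\xi})$. Here $\xi$ ranges over $\mathfrak{so}(n)$-valued $C^{2,1/2}$ functions of mean zero, and the values are $C^{0,1/2}$ functions of mean zero. The derivative in $\xi$ at $(t,0)$ is $\xi\mapsto d^*_{\tilde g}(d\xi+\omega\xi-\xi\omega)$, a compact perturbation of an isomorphism. If $\xi$ lies in its kernel, then \eqref{FP} and the Poincar\'e inequality give
\[
\|d\xi\|_{L^2}^2\leq C\big\||\omega||\xi|\big\|_{L^2}\|d\xi\|_{L^2}\leq C\eps\|d\xi\|_{L^2}^2,
\]
so $\xi=0$. The implicit function theorem provides Coulomb gauges for $t'$ near $t$. They are smooth by elliptic regularity. They satisfy $[\omega]_{2m}\leq4C_1\eps$ by continuity, so $t'\in\mathcal T$ by Step 2.

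Thus $1\in\mathcal T$. Since $A_1=A$ and $\tilde g=g$ on $B_1$, the result follows.
\end{proof}

\subsubsection{Regularity of the transition maps}
The next result adapts the regularity theorem for Coulomb bundles in \cite{Sil} to our setting.

\begin{proposition}\label{transition}
Let $g$ satisfy \eqref{close} on $B_1$. Let $\theta,\theta'$ be Coulomb coframes on $B_1$ with $[\omega]_{2m},[\omega']_{2m}\leq\eps\leq\eps_1$. Then there is a constant matrix $O\in O(n)$ such that $|\theta-O\theta'|\leq C\eps$ on $B_{1/2}$.
\end{proposition}
\begin{proof}
Write $\theta=h\theta'$, so that $dh=h\omega'-\omega h$. Put $\mathsf a^{ij}=\sqrt{\det g}\,g^{ij}$, and let $V=|\omega|+|\omega'|$, extended by zero outside $B_1$. Both coframes are Coulomb, so
\[
\partial_i(\mathsf a^{ij}\partial_jh)=\mathsf a^{ij}(\partial_ih\,\omega'_j-\omega_j\,\partial_ih).
\]
In particular $|\operatorname{div}(\mathsf a\nabla h)|\leq CV|\nabla h|$. Let $\bar h$ be the mean of $h$ over $B_1$. As $|\nabla h|\leq CV$ and $2n/3\leq n-1<2m$, the Sobolev inequality gives
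\begin{equation}\label{lower}
\|h-\bar h\|_{L^{2n}(B_1)}\leq C\|\nabla h\|_{L^{2n/3}(B_1)}\leq C\eps .
\end{equation}
Take $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{1/2}$, and set $w=\zeta(h-\bar h)$. Then $\Delta w=\operatorname{div}X+f$, where
\[
X=(1-\mathsf a)\nabla w+(h-\bar h)\mathsf a\nabla\zeta,\qquad f=\mathsf a\nabla\zeta\cdot\nabla h+\zeta\operatorname{div}(\mathsf a\nabla h).
\]
On $B_1$ we have $|f|\leq C|\nabla h|+CV(|\nabla w|+|h-\bar h|)$. Recall that $I_1$ maps $L^{2n/3}$ to $L^{2n}$. The Calder\'on--Zygmund inequality, \eqref{FP} and \eqref{lower} now yield
\[
\|\nabla w\|_{L^{2n}}\leq C\|X\|_{L^{2n}}+C\big\|I_1|f|\big\|_{L^{2n}}\leq C(\delta_0+\eps)\|\nabla w\|_{L^{2n}}+C\eps .
\]
The left side is finite because $h$ is smooth. For $\delta_0,\eps_1$ small we conclude that $\|\nabla h\|_{L^{2n}(B_{1/2})}\leq C\eps$. By Morrey's embedding we may take $O=h(0)$.
\end{proof}

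\subsection{Bounded primitives in Morrey spaces}
The condition $2m>n-1$ is essential in the next result. Its case $2m=n$ follows from \cite{BB}; see also the circulation inequality of Bourgain, Brezis and Mironescu \cite{BBM}. Step 2 of the proof is a discrete form of the surgery on curves used by Hernandez and Spector \cite{HeSp}.

\begin{proposition}\label{primitive}
Let $\alpha$ be a smooth real $1$-form on $B_1$ with $[d\alpha]_{2m,B_1}\leq\eps$, where $\eps>0$. Put $\kappa_0=1/(8\sqrt n)$. Then there is $f\in C^\infty(B_{\kappa_0})$ with $|df-\alpha|\leq C\eps$ on $B_{\kappa_0}$.
\end{proposition}
\begin{proof}
Write $q=2m$ and $Q=[-2\kappa_0,2\kappa_0]^n\subset\overline{B_{1/4}}$.\smallskip

\noindent\textbf{Step 1: Regular loops.} Let $\sigma$ be a closed polygonal path in $Q$ of length $\ell>0$. Suppose that its length in any ball of radius $s$, counted with multiplicity, is at most $\Lambda s$, where $\Lambda=\Lambda(n)\geq1$. We claim that
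\begin{equation}\label{loop}
\Big|\int_\sigma\alpha\Big|\leq C_2\eps\ell .
\end{equation}
Note that $\ell\leq\Lambda$, and put $s_1=\ell/(4\Lambda)$. Fix a mollifier $\varrho$ supported in $B_1$, and let $\alpha_s=\int\alpha(\cdot+sz)\varrho(z)\,dz$ for $0\leq s\leq s_1$. Since $\sigma$ is closed, Cartan's formula gives $\frac{d}{ds}\int_{\sigma+sz}\alpha=\int_{\sigma+sz}\iota_zd\alpha$. Therefore
\[
\Big|\frac{d}{ds}\int_\sigma\alpha_s\Big|\leq C\int|d\alpha|\,w_s,\qquad w_s(y):=s^{-n}\,\ell\big(\sigma\cap B(y,s)\big).
\]
We have $\|w_s\|_{L^1}\leq C\ell$ and $\|w_s\|_{L^\infty}\leq\Lambda s^{1-n}$. Moreover $w_s$ is supported in $B_1$, within distance $2\ell$ of a given point of $\sigma$. By H\"older's inequality,
\[
\int|d\alpha|\,w_s\leq C\eps\,\ell^{\frac nq-1}\cdot\ell^{1-\frac1q}s^{-\frac{n-1}{q}}=C\eps\,(\ell/s)^{\frac{n-1}{q}} .
\]
As $q>n-1$, the integral of the right side over $0<s<s_1$ is at most $C\eps\ell$. Finally, $|d\alpha_{s_1}|\leq C\eps/s_1$ on $Q$, and $\sigma$ bounds a cone in $Q$ of area at most $\ell^2$. So $|\int_\sigma\alpha_{s_1}|\leq C\eps\ell$, which proves \eqref{loop}.\smallskip

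\noindent\textbf{Step 2: All lattice loops.} Let $\tau=2\kappa_0/k$ with $k\in\mathbb N$, and consider paths along the edges of the lattice $\tau\mathbb Z^n\cap Q$. We show by induction on the number of edges that every closed lattice path $\sigma$ satisfies
\begin{equation}\label{allloops}
\Big|\int_\sigma\alpha\Big|\leq2C_2\eps\,\ell(\sigma).
\end{equation}
Call a lattice subpath of positive length, from $x$ to $y$, \emph{wasteful} if its length is at least $3\sum_i|x_i-y_i|$. The path $\sigma$ itself is wasteful. Let $\sigma_1$ be a shortest wasteful subpath. Join its endpoints by a lattice path $\sigma_2$ of minimal length that consists of at most $n$ segments. Then $\ell(\sigma_2)\leq\ell(\sigma_1)/3$.

Remove the last edge of $\sigma_1$. The remaining path has no wasteful subpath. In particular it is simple, so its length in a ball of radius $s<\tau$ is at most $Cs$. Its part in a ball of radius $s\geq\tau$ is contained in a subpath with endpoints in the concentric ball of radius $2s$, and so has length at most $12\sqrt n\,s$. Hence the loop formed by $\sigma_1$ and the reverse of $\sigma_2$ satisfies the hypothesis of Step 1, for a suitable $\Lambda(n)$. The integral of $\alpha$ over this loop is at most $\frac43C_2\eps\,\ell(\sigma_1)$ in absolute value.

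Replacing $\sigma_1$ by $\sigma_2$ in $\sigma$ gives a closed path of length at most $\ell(\sigma)-\frac23\ell(\sigma_1)$. Applying the induction hypothesis to it and adding, we get \eqref{allloops}.\smallskip

\noindent\textbf{Step 3: The primitive.} For a lattice point $x$, let $f_\tau(x)$ be the infimum of $\int_\sigma\alpha+2C_2\eps\,\ell(\sigma)$ over lattice paths $\sigma$ from $0$ to $x$. By \eqref{allloops} it is finite and $f_\tau(0)=0$. For lattice points $x,y$ on a common lattice line,
\[
\Big|f_\tau(y)-f_\tau(x)-\int_{[x,y]}\alpha\Big|\leq2C_2\eps|x-y| .
\]
So the $f_\tau$ have uniformly Lipschitz extensions to $Q$. A subsequence converges as $\tau\to0$ to a Lipschitz function $f$ with $|\partial_if-\alpha_i|\leq2C_2\eps$ almost everywhere. Since $\alpha$ is uniformly continuous on $Q$, a sufficiently fine mollification of $f$ has the required property.
\end{proof}

\subsection{Two lemmas on paths}
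This subsection is needed only for Theorem \ref{semmes}. Here $n\geq2$, and constants depend only on $n$.

\subsubsection{Avoiding small holes}
Holes of relative radius $b$ remove a fraction of order $b^n$ of the volume, but avoiding them costs only a fraction of order $b^{n+1}$ of the length. This is the principle behind \cite{Bishop}.

\begin{lemma}\label{avoid}
Let $0<b<1/100$, let $Y\subset\R^n$ be $t$-separated, and let $\sigma$ be a polygonal path with at most $V$ segments. Then there is a polygonal path $\sigma'$ such that
\begin{enumerate}[(i)]
\item $\operatorname{dist}(\sigma',Y)\geq bt$;
\item $\sigma'$ lies within distance $t$ of $\sigma$, and its endpoints lie within distance $t$ of those of $\sigma$;
\item $\ell(\sigma')\leq(1+C_3b^{n+1})\ell(\sigma)+C_3Vt$, and $\sigma'$ has at most $C_3(V+\ell(\sigma)/t)$ segments.
\end{enumerate}
\end{lemma}
\begin{proof}
Translate $\sigma$ by a vector in $B_{t/10}$. On average over this vector, the length of the translate inside $\bigcup_{y\in Y}B(y,2bt)$ is at most $Cb^n\ell(\sigma)$. Fix a translate with this property.

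The closed balls $D_y$ of radius $t/4$ about the points $y\in Y$ are disjoint. We modify each maximal subpath in $D_y$ that meets $B(y,bt)$.

At most $V+1$ of these subpaths contain a vertex or an endpoint. Replace each of them by a path in $D_y\setminus B(y,bt)$ with at most $C$ segments and length at most $Ct$. If an endpoint of the whole path lies in $B(y,bt)$, it is moved to $\partial D_y$.

Every other such subpath is a chord of $D_y$ with length at least $bt$ inside $B(y,2bt)$. So there are at most $Cb^{n-1}\ell(\sigma)/t$ of them. Replace each by two segments meeting at the point at distance $2bt$ from $y$ in the direction of the midpoint of the chord. If the midpoint is $y$, use any direction orthogonal to the chord. The two segments avoid $B(y,bt)$, and they are longer than the chord by at most $Cb^2t$. Summing gives (iii).
\end{proof}

\subsubsection{Corrugations}
Call a hypersurface of $\R^{n+1}$ \emph{admissible} if it is the image of $\R^n\times\{0\}$ under a smooth embedding that is the identity outside a compact set. Such a hypersurface has bounded curvature and a tubular neighborhood of positive width.

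\begin{lemma}\label{corrugate}
There is $c_0=c_0(n)\in(0,1)$ with the following property. Let $S$ be admissible, let $0<\eps<1/10$, and let $\chi\in C_c^\infty(\R^{n+1};[0,1])$. For every sufficiently small $\lambda>0$ there is $u\in C^\infty(S)$ with
\[
\operatorname{supp}u\subset\operatorname{supp}\chi,\qquad|u|\leq\lambda,\qquad|\nabla u|\leq2\eps,
\]
such that $T(x)=x+u(x)\nu(x)$ is a diffeomorphism of $S$ onto an admissible hypersurface $S'$, and the following hold.
\begin{enumerate}[(i)]
\item The Jacobian of $T$ is at most $2$, and $|\nu'\circ T-\nu|\leq3\eps$.
\item Let $\sigma'$ be a Lipschitz path in $S'$ whose $\lambda$-neighborhood lies in $\{\chi=1\}$. Then there is a Lipschitz path $\sigma$ in $S$, within distance $3\lambda$ of $\sigma'$ and with endpoints within distance $\lambda$ of those of $\sigma'$, such that
\[
\ell(\sigma)\leq(1-c_0\eps^2)\,\ell(\sigma')+2\lambda .
\]
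\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be a maximal $\lambda$-separated subset of $S$, and let $D=\operatorname{dist}(\cdot,Z)$ on $\R^{n+1}$. Consider a segment of length $\lambda$ that starts on $S$. On it $D\leq2\lambda$, and it meets at most $C$ Voronoi cells of $Z$. These cells are convex, so $D^2=|\cdot-z|^2$ for a fixed $z$ on a subsegment of length $\lambda/C$. There $D^2$ oscillates by at least $c\lambda^2$. Hence $D$ oscillates on the segment by at least $4c_1\lambda$, for some $c_1=c_1(n)\in(0,1)$.

Let $\tilde D$ be a mollification of $D$ with $|\tilde D-D|\leq c_1\lambda/2$. It is $1$-Lipschitz and oscillates by at least $3c_1\lambda$ on every such segment. Put $u=\eps\chi\tilde D$. For small $\lambda$ it satisfies the stated bounds and $T$ is an embedding. From $dT=1+u\,d\nu+\nu\,du$ we obtain (i) and
\begin{equation}\label{metric}
|dT(X)|^2=(1+O(\lambda))|X|^2+du(X)^2 ,
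\end{equation}
where $O(\lambda)$ depends on $S$.

For (ii), cut the path $T^{-1}\sigma'$ each time it first reaches distance $\lambda$ from the previous cutting point. We get finitely many arcs with chords of length $\lambda$, and a last arc with a shorter chord. Consider one of the former. If its length is less than $(1+c_1^2/2)\lambda$, then it lies in a thin ellipsoid with foci at its endpoints, and it passes within $c_1\lambda$ of every point of its chord. In that case $u$ oscillates along it by at least $c_1\eps\lambda$. In either case \eqref{metric} shows that its image under $T$ has length at least $(1+3c_0\eps^2)\lambda$, for a suitable $c_0(n)$ and small $\lambda$.

Now replace every arc by a minimizing geodesic of $S$ with the same endpoints. Each of these has length at most $(1+O(\lambda))\lambda$. The resulting path $\sigma$ satisfies (ii).
\end{proof}

\section{Coulomb charts}\label{charts}
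\subsection{Existence and the role of the connection}
\begin{definition}
A \emph{Coulomb chart with error $\eta$} on an open set $U\subset M$ is a pair $(F,\theta)$, where $\theta$ is a Coulomb coframe on $U$, the map $F:U\to\R^n$ is smooth and $e^\eta$-bi-Lipschitz for the distance of $M$, and
\[
[\omega]_{2m,U}\leq\eta,\qquad\sup_U|dF-\theta|\leq\eta .
\]
\end{definition}

Rigid motions of $\R^n$ act on Coulomb charts, by composition on $F$ and by their linear part on $\theta$. They preserve the error, and so does rescaling.

\begin{proposition}\label{improve}
There are $\kappa,\eps_2>0$, depending only on $n,m$, with the following property. Let $\phi$ be a $\delta_0$-chart of radius $r$ at $x$, with image in an open set $U$ such that $[\Rm]_{m,U}\leq\eps$, where $0<\eps\leq\eps_2$. Then $B(x,\kappa r)$ carries a Coulomb chart with error $C\eps$.
\end{proposition}
\begin{proof}
Rescale so that $r=2$. The metric $\phi^*g$ satisfies \eqref{close} and $[\Rm]_{m,B_2}\leq C\eps$. Proposition \ref{existence} gives a Coulomb coframe $\theta$ on $B_1$, and $[d\theta]_{2m}\leq C[\omega]_{2m}\leq C\eps$ by \eqref{structure}. Applying Proposition \ref{primitive} to each $\theta^i$, we get a smooth map $F:B_{\kappa_0}\to\R^n$ with $F(0)=0$ and $|dF-\theta|\leq C\eps$.

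By Lemma \ref{inversion}(i), we may regard $F$ and $\theta$ as defined on the relatively compact ball $B(x,\kappa_0/2)$, with comparable Morrey norms. Since $\theta$ is orthonormal, $e^{-C\eps}g\leq F^*g_0\leq e^{C\eps}g$. Lemma \ref{inversion}(ii) gives a $C\eps$-chart of radius $\kappa_0/4$ inverse to $F$. By Lemma \ref{inversion}(i), $F$ is $e^{C\eps}$-bi-Lipschitz on $B(x,\kappa_0/32)$.
\end{proof}

\begin{theorem}[Rigidity of the transition maps]\label{overlap}
Let $(F,\theta)$ and $(F',\theta')$ be Coulomb charts with error $\eta$ on a relatively compact ball $B(x,r)$. If $\eta$ is small in terms of $n,m$, then there is $O\in O(n)$ with
\[
|dF-O\,dF'|\leq C\eta\qquad\text{on }B(x,r/8).
\]
\end{theorem}
\begin{proof}
We may assume that $F(x)=0$ and $r=2$. By Lemma \ref{inversion}, $F^{-1}$ restricts to a $\delta_0$-chart of radius $1$, and the image of $B_{1/2}$ contains $B(x,1/4)$. Proposition \ref{transition} in this chart gives $|\theta-O\theta'|\leq C\eta$ there. The claim follows from the definition of a Coulomb chart.
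\end{proof}

\subsection{Example of a spiral}
Theorem \ref{overlap} is false for general $\delta$-charts, even when $g$ is flat. Let $\mathcal R_t$ be the rotation of $\R^n$ by the angle $t$ in a fixed plane. Choose a smooth function $\psi$, equal to $\pi$ near $0$ and to $0$ on $[1/100,\infty)$, with $|s\psi'(s)|\leq\delta/2$. Then $\phi(z)=\mathcal R_{\psi(|z|)}z$ is a $\delta$-chart of Euclidean space. Its differential takes both values $1$ and $\mathcal R_\pi$, however small $\delta$ is, and the average of $\phi$ and the identity is singular at $0$.

\section{Proof of the main results}\label{proofs}
\subsection{Proof of Theorems \ref{main}, \ref{immersions}, \ref{graphs}}
\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
For $x\in B(x_0,R)$ put $D(x)=R-d(x,x_0)$. Let $s(x)$ be the supremum of all $r\leq D(x)/2$ for which there is a $\delta_0$-chart of radius $r$ at $x$. Such a chart has image in $B(x_0,R)$. Normal coordinates and compactness show that
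\[
\mu:=\inf_{x\in B(x_0,R)}\frac{s(x)}{D(x)}>0 .
\]
We claim that $\mu\geq c(n,m,v)$ if $\eps\leq\eps_0(n,m,v)$. If not, there is a sequence of manifolds $M_k$, satisfying the hypotheses with the same $v$, such that $\eps_k\to0$ and $\mu_k\to0$. Below, $o(1)$ denotes quantities that tend to zero uniformly as $k\to\infty$.\smallskip

\noindent\textbf{Step 1: Local Coulomb charts.} Choose $x_k$ with $s(x_k)\leq2\mu_kD_k$, where $D_k=D(x_k)$. Rescale the metric so that $\mu_kD_k=400/\kappa$. Then $D_k\to\infty$ and
\begin{equation}\label{contra}
s(x_k)\leq800/\kappa .
\end{equation}
Every $y\in B(x_k,D_k/2)$ has $s(y)\geq\mu_kD_k/2=200/\kappa$. By Proposition \ref{improve}, the ball $B(y,100)$ carries a Coulomb chart $(F_y,\theta_y)$ with error $o(1)$ and $F_y(y)=0$. The image of $F_y$ contains $B_{50}$, by Lemma \ref{inversion}(ii).\smallskip

\noindent\textbf{Step 2: The limit is Euclidean.} These charts give uniform local covering bounds. So a subsequence of the balls $B(x_k,D_k/2)$, pointed at $x_k$, converges in the pointed Gromov--Hausdorff sense to a proper length space $X$. Each ball of radius $10$ in $X$ is isometric to a Euclidean ball. Thus $X$ is a complete flat $n$-manifold.

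Unit balls have volume at most $C$. By \eqref{noncollapse}, for fixed $T\geq1$ and large $k$, the ball $B(x_k,T)$ therefore contains a $1$-separated set with at least $cvT^n$ points. Passing to the limit, we see that $X$ has volume growth of order $T^n$.

If $X$ were not simply connected, it would be covered by the quotient of $\R^n$ by the cyclic group generated by an isometry without fixed points. Such a group has a slab as a fundamental domain, so the volume growth would be $O(T^{n-1})$. Hence $X=\R^n$.\smallskip

\noindent\textbf{Step 3: Aligning the charts.} Fix $T=2000/\kappa$. By Step 2 there are maps $\Psi_k:B(x_k,T+100)\to\R^n$ that change distances by $o(1)$. Let $Y$ be a maximal $1$-separated subset of $B(x_k,T)$. For $y\in Y$, the map $\Psi_k\circ F_y^{-1}$ changes distances on $B_{50}$ by $o(1)$, so it is within $o(1)$ of a rigid motion. Let this motion act on $(F_y,\theta_y)$, and keep the notation. Then $|F_y-\Psi_k|=o(1)$ on $B(y,40)$.

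Let $y,z\in Y$ with $d(y,z)\leq4$. Both charts are defined on $B(y,96)$. By Theorem \ref{overlap} there is $O\in O(n)$ with $|dF_y-O\,dF_z|=o(1)$ on $B(y,12)$. On this ball we also have $|F_y-F_z|=o(1)$, so $(1-O)F_z$ has oscillation $o(1)$. The set $F_z(B(y,12))$ contains a unit ball, and therefore $|O-1|=o(1)$. We have shown that
\begin{equation}\label{C1}
|F_y-F_z|+|dF_y-dF_z|=o(1)\qquad\text{on }B(y,12).
\end{equation}

\noindent\textbf{Step 4: Gluing the charts.} The balls $B(y,2)$, $y\in Y$, have bounded overlap, and the balls $B(y,1)$ cover $B(x_k,T)$. Using radial cutoff functions in the charts, we obtain a smooth partition of unity $\{\chi_y\}$ on $B(x_k,T)$ with $\operatorname{supp}\chi_y\subset B(y,2)$ and $|d\chi_y|\leq C$. Put $F=\sum_z\chi_zF_z$. On $B(y,1)\cap B(x_k,T)$,
\[
dF-dF_y=\sum_z\chi_z(dF_z-dF_y)+\sum_z(F_z-F_y)\,d\chi_z=o(1)
\]
by \eqref{C1}. Hence $F^*g_0=(1+o(1))g$ on $B(x_k,T)$, as quadratic forms. For large $k$, Lemma \ref{inversion}(ii) gives a $\delta_0$-chart of radius $T/2=1000/\kappa$ at $x_k$. Since $D_k\to\infty$, this contradicts \eqref{contra} and proves the claim.\smallskip

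\noindent\textbf{Step 5: Conclusion.} By the claim there is a $\delta_0$-chart of radius $cR$ at $x_0$. After decreasing $c$, Proposition \ref{improve} gives a Coulomb chart with error $C\eps$ on $B(x_0,cR)$. This proves (i).

For (ii), apply (i) for every $R$, with the normalization $F(x_0)=0$. The images contain $B_{cR/2}$ by Lemma \ref{inversion}(ii). Along a sequence $R\to\infty$, the maps and their inverses converge locally uniformly. The limit is an $e^{C\eps}$-bi-Lipschitz homeomorphism of $M$ onto $\R^n$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{immersions}}]
Here constants may also depend on $N$. The Gauss equation gives $[\Rm]_m\leq C\eps^2$.\smallskip

\noindent\textbf{Step 1: Noncollapsing.} We argue as in \cite{Topping}. The Michael--Simon inequality \cite{MiSi} states that $\|f\|_{L^{n/(n-1)}}\leq C\int(|\nabla f|+|H||f|)$ for compactly supported Lipschitz functions $f$, where $H$ is the mean curvature. Fix $x$, and let $w(r)=r^{-n}\vol B(x,r)$ for $0<r<R-d(x,x_0)$. This function is locally Lipschitz, and $w(0+)=|B_1|$. By H\"older's inequality,
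\[
\int_{B(x,r)}|H|\leq C\eps\,r^{n-1}w^{1-\frac1{2m}} .
\]
Applying the Michael--Simon inequality to approximations of the indicator function of $B(x,r)$, we get, for almost every $r$,
\[
rw'\geq c\,w^{1-\frac1n}-nw-C\eps\,w^{1-\frac1{2m}} .
\]
Choose $v=v(n)<|B_1|/2$ so that $cw^{1-1/n}\geq2nw$ for $w\leq2v$. For small $\eps_0$ the right side is positive whenever $v\leq w\leq2v$. So $w$ never falls to $v$, and \eqref{noncollapse} holds.\smallskip

\noindent\textbf{Step 2: The ambient distance.} The proof of Theorem \ref{main} gives a Coulomb chart $(F,\theta)$ with error $C\eps^2$ and $F(x_0)=0$, whose inverse $\phi$ is defined on $B_r$ with $r=cR$. Let $E:B_r\to\R^{N\times n}$ be the matrix whose columns are the images under $d\Phi$ of the frame dual to $\theta$. These columns are orthonormal, and
\[
|d(\Phi\circ\phi)-E|\leq C\eps^2,\qquad|\nabla E|\leq C(|\omega|+|\II|)\circ\phi .
\]
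In particular $[\nabla E]_{2m,B_r}\leq C\eps$.

Take distinct $x,y\in B_{r/4}$. Put $l=|x-y|$, and consider the unit vector field $e=E(y-x)/l$. Let $B\subset B_r$ be the ball of radius $l$ about the midpoint of $[x,y]$, and let $\bar e$ be the mean of $e$ over $[x,y]$. Since $2m>n-1$, Morrey's embedding on the discs orthogonal to the segment shows that $W^{1,2m}(B)$ has a bounded trace in $L^{2m}([x,y])$. With the Poincar\'e inequality and scaling, this gives
\[
1-|\bar e|^2=\fint_{[x,y]}|e-\bar e|^2\leq C\Big(l^{2m-n}\int_B|\nabla E|^{2m}\Big)^{1/m}\leq C\eps^2 .
\]
On the other hand, $|\Phi(\phi(y))-\Phi(\phi(x))-l\bar e|\leq C\eps^2l$. So $\Phi\circ\phi$ is $e^{C\eps^2}$-bi-Lipschitz on $B_{r/4}$, which proves (i).

If $M$ is complete, we let $R\to\infty$ and find that $\Phi$ is $e^{C\eps^2}$-bi-Lipschitz on $M$. Together with Theorem \ref{main}(ii) this proves (ii).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{graphs}}]
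The first statement is the case $2m=n$ of the second. As $4m>n$, the function $u$ is continuous. Assume that the given point lies over $0$. For small $\eps>0$, choose $R$ with $\overline{B_{2R}}\subset U$ and $[D^2u]_{2m,B_{2R}}\leq\eps$. The mollifications $u_k$ converge to $u$ uniformly on $B_{3R/2}$ and satisfy $[D^2u_k]_{2m,B_{3R/2}}\leq C\eps$.

Let $W=(1+|\nabla u_k|^2)^{1/2}$. The graph of $u_k$ has volume element $W\,dx$ and satisfies $|\II|\leq|D^2u_k|/W$. Its geodesic balls project into Euclidean balls of the same radius. Hence the geodesic ball of radius $R$ about $(0,u_k(0))$ is relatively compact, and $[\II]_{2m}\leq C\eps$ on it.

Theorem \ref{immersions} gives $e^{C\eps^2}$-bi-Lipschitz maps of $B_{cR}$ into the graphs of the $u_k$ that send $0$ to $(0,u_k(0))$. A subsequence converges to an $e^{C\eps^2}$-bi-Lipschitz map into the graph of $u$. That graph is a topological $n$-manifold, so the image is open in it by invariance of domain. It remains to take $\eps$ so small that $e^{C\eps^2}\leq L$.
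\end{proof}

\subsection{Proof of Theorems \ref{sharp}, \ref{semmes}}
\begin{proof}[\textbf{Proof of Theorem \ref{sharp}}]
We create a shortcut along a line. Fix a smooth $\psi:\R\to[0,1]$ with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[1,\infty)$. For $\Lambda,T\geq2$ define, on $\R^{n-1}\times\R$,
\[
g=|dy|^2+f(y)^2dz^2,\qquad f(y)=\Lambda^{-\psi(-T^{-1}\log|y|)} .
\]
Then $\Lambda^{-1}\leq f\leq1$, with $f=1$ for $|y|\geq1$ and $f=\Lambda^{-1}$ for $|y|\leq e^{-T}$. So $g$ is smooth and complete. Its curvature is supported in $\{e^{-T}\leq|y|\leq1\}$ and satisfies $|\Rm|\leq C|D^2f|/f\leq C_\Lambda T^{-1}|y|^{-2}$. As $n\geq4$,
\[
\int_{\R^{n-1}}|\Rm|^{\frac{n-1}{2}}dy\leq C_\Lambda T^{1-\frac{n-1}{2}}\longrightarrow0\qquad(T\to\infty).
\]
A geodesic ball of radius $r$ lies in the product of a ball of radius $r$ and an interval of length $2\Lambda r$. By H\"older's inequality in $y$, the integral of $|\Rm|^m$ over it is at most $C\Lambda r^{n-2m}\|\Rm\|^m_{L^{(n-1)/2}(\R^{n-1})}$. Hence $[\Rm]_m\leq\eps$ for $T$ large.

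Given $(y,z)$ and $r$, move $y$ radially outwards by $r/2$, to a point $y'$. For $T$ large we have $|\nabla\log f|\leq1/|y|$ everywhere, so $f\geq f(y')/2$ within distance $r/8$ of $y'$. The ball $B((y,z),r)$ contains
\[
\{(y'',z''):|y''-y'|<r/8,\ |z''-z|<r/(8f(y'))\}.
\]
Its volume is therefore at least $v(n)r^n$.

On the other hand, travelling first along the axis shows that $B(0,4)$ contains $\{1<|y|<2,\ |z|<2\Lambda\}$. So $\vol B(0,4)\geq c\Lambda$. An $L$-bi-Lipschitz map of this ball into $\R^n$ would force $\vol B(0,4)\leq CL^{2n}$, which fails for large $\Lambda$. Rescaling the metric finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{semmes}}]
We may assume that $\eps$ is small, and it suffices to obtain $\gamma(S)\leq C\eps$ with $C=C(n)$. We write $|\cdot|$ for $n$-dimensional Hausdorff measure.\smallskip

\noindent\textbf{Step 1: Parameters.} Choose $J\in\mathbb N$ with $(1-c_0\eps^2)^J\leq1/(16L^2)$. Let $\beta\in(0,1/2)$ be small in terms of $n,J,\eps$, as specified in Step 3. For small $a>0$ put
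\[
b=32L^2a,\qquad K=\lceil c_2^{-1}a^{-n}\log(1/\beta)\rceil,
\]
where $c_2=c_2(n)$ comes from Step 2. Since $Kb^{n+1}\to0$ as $a\to0$, we can fix $a$ so that
\begin{equation}\label{budget}
b<1/100,\qquad C_3JKb^{n+1}\leq1/10 .
\end{equation}
The construction has $J$ rounds. Round $j$ uses, in this order, a scale $\rho_j$, scales $s_k$ for $(j-1)K<k\leq jK$, and a scale $\lambda_j$. We take $\rho_1\leq1/(1000L^2)$. Each later scale is at most $\eps a/100$ times the preceding one, and may be taken as small as we wish in terms of everything constructed before it.

Put $t_k=s_k/(2L)$, $V_0=1$ and $V_k=C_3(V_{k-1}+1/t_k)$. We always choose $s_k$ so small that
\begin{equation}\label{vertices}
C_3V_{k-1}t_k\leq\frac{1}{10LJK}.
\end{equation}

\noindent\textbf{Step 2: Construction.} Let $S_0=\R^n\times\{0\}$, and suppose that the admissible hypersurface $S_{j-1}$ is given. Choose $\rho_j$ so small that, in each ball of radius $10\rho_j$ centered on it, $S_{j-1}$ is the graph of an $\eps$-Lipschitz function over a hyperplane. Let $P_j$ be a maximal $\rho_j$-separated subset of $S_{j-1}\cap\overline{\bB(0,4)}$.

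For each index $k$ of round $j$, let $Z_k$ be a maximal $s_k$-separated subset of $S_{j-1}$. The \emph{holes of generation $k$} are the balls $\bB(z,as_k)$, $z\in Z_k$.

Let $A\subset S_{j-1}$ be a compact set given before $s_k$ is chosen. At least $c|A|s_k^{-n}$ points of $Z_k$ lie within distance $s_k$ of $A$. Their holes are disjoint, and each cuts out area at least $c(as_k)^n$ from the $2s_k$-neighborhood of $A$ in $S_{j-1}$. The area of this neighborhood tends to $|A|$ as $s_k\to0$. So for small $s_k$, the part of $A$ outside the holes of generation $k$ has area at most $(1-c_2a^n)|A|$, with $c_2=c_2(n)$.

We apply this $K$ times, starting from the finitely many sets $S_{j-1}\cap\overline{\bB(p,\rho_j)}$, $p\in P_j$. Let $E_j$ be the part of $S_{j-1}\cap\overline{\bB(0,4)}$ outside all holes of round $j$. By the choice of $K$,
\begin{equation}\label{sparse}
|E_j\cap\overline{\bB(p,\rho_j)}|\leq C\beta\rho_j^n\qquad\text{for all }p\in P_j .
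\end{equation}
Choose a cutoff function $\chi_j$, supported in $\bB(0,4)$ and outside the holes of round $j$, which equals $1$ on
\[
\bB(0,3)\setminus\bigcup\{\bB(z,2as_k):z\in Z_k,\ (j-1)K<k\leq jK\}.
\]
Lemma \ref{corrugate}, with $\chi_j$ and a small $\lambda_j$, gives a map $T_j:S_{j-1}\to S_j$. By part (i) of that lemma, $S_j$ has the following property.
\begin{itemize}
\item[$(*)$] In each ball of radius $4\rho_j$ centered on $S_j$, the hypersurface $S_j$ is a $C\eps$-Lipschitz graph over a hyperplane, and its normal is within $C\eps$ of a constant.
\end{itemize}
This completes round $j$. We set $S=S_J$. It coincides with $S_0$ outside $\bB(0,5)$, and it meets $\bB(0,1)$.\smallskip

\noindent\textbf{Step 3: The chord-arc constant.} Let $\Theta_j=\sup_{x,r}r^{-n}|S_j\cap\bB(x,r)|$. Using $(*)$ for $r\leq\rho_j$ and the Jacobian bound for $r\geq\rho_j$, we get $\Theta_j\leq\max\{C,2^{n+1}\Theta_{j-1}\}$. So all $\Theta_j$ are bounded by a constant $C_J$ that depends only on $n$ and $J$. For $r\geq\rho_j$, a ball of radius $3r$ then contains at most $C_J(r/\rho_j)^n$ points of $P_j$, and \eqref{sparse} gives
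\begin{equation}\label{sparse2}
|E_j\cap\bB(x,2r)|\leq C_J\beta r^n\qquad\text{for all }x\text{ and all }r\geq\rho_j .
\end{equation}

Let $x\in S$ and $r>0$. Put $\rho_0=\infty$ and $\rho_{J+1}=0$, and choose $j$ with $\rho_{j+1}\leq r<\rho_j$. For $i>j$, the hypersurfaces $S_i$ and $S_{i-1}$ agree, together with their normals, outside $E_i\cup T_i(E_i)$. By \eqref{sparse2}, $S$ and $S_j$ therefore agree in $\bB(x,r)$, together with their normals, outside a set of measure at most $3JC_J\beta r^n$. We fix $\beta$ so that $3JC_J\beta\leq\eps$.

Moreover, every point of $S$ is within $\sum_{i>j}\lambda_i\leq\eps r$ of $S_j$. By $(*)$, which is trivial for $j=0$, there is a unit vector $e$ such that
\[
cr^n\leq|S\cap\bB(x,r)|\leq Cr^n,\qquad\fint_{S\cap\bB(x,r)}|\nu-e|\leq C\eps,
\]
and $|\langle y-x,e\rangle|\leq C\eps r$ for all $y\in S\cap\bB(x,r)$. These constants depend only on $n$. Hence $\gamma(S)\leq C\eps$.\smallskip

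\noindent\textbf{Step 4: The obstruction.} We show that
\begin{equation}\label{obstruction}
\text{there is no $L$-bi-Lipschitz map }f:B_{1/L}\to S\text{ with }|f(0)|\leq1 .
\end{equation}
This implies (i). Suppose that $f$ is such a map. For each $z\in Z_k$ such that $\bB(z,4as_k)$ meets the image of $f$, pick one point of $f^{-1}(\bB(z,4as_k))$. These points form a $t_k$-separated set $Y_k$. Each such preimage lies in the ball of radius $8Las_k=bt_k/2$ about the chosen point.

Start with a segment of length $1/(2L)$ centered at $0$, and apply Lemma \ref{avoid} to $Y_1,\dots,Y_{JK}$ in turn. By \eqref{budget}, \eqref{vertices} and induction, the $k$-th path has at most $V_k$ segments and length at most
\[
e^{1/10}\Big(\frac1{2L}+\frac1{10L}\Big)\leq\frac1L .
\]
Since $\sum_kt_k\leq1/(8L)$, the last path lies in $B_{1/L}$ and its endpoints are at least $1/(4L)$ apart. Since $\sum_{i>k}t_i\leq bt_k/2$, it stays at distance at least $bt_k/2$ from $Y_k$ for every $k$.

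Let $\sigma_J$ be its image under $f$. This is a path in $S_J\cap\overline{\bB(0,2)}$ of length at most $1$. Its endpoints are at least $1/(4L^2)$ apart, and it avoids all the balls $\bB(z,4as_k)$, $z\in Z_k$.

Now apply Lemma \ref{corrugate}(ii) for $j=J,\dots,1$, each time turning a path $\sigma_j$ in $S_j$ into a path $\sigma_{j-1}$ in $S_{j-1}$. The lemma applies at every stage. Indeed, $\sigma_j$ is within $\sum_{i>j}3\lambda_i\leq\lambda_j$ of $\sigma_J$, and $\lambda_j\leq as_k/100$ for all $k$ of round $j$. So the $\lambda_j$-neighborhood of $\sigma_j$ lies in $\{\chi_j=1\}$. We end with a path $\sigma_0$ such that
\[
\frac1{4L^2}-2\sum_j\lambda_j\leq\ell(\sigma_0)\leq(1-c_0\eps^2)^J+2\sum_j\lambda_j .
\]
As $\sum_j\lambda_j\leq1/(1000L^2)$, this contradicts the choice of $J$.\smallskip

\noindent\textbf{Step 5: A single hypersurface.} For $i\geq2$, take the hypersurface just constructed with $L=i$. Rescale and translate it so that $\bB(0,5)$ becomes $D_i=\bB(2^{-i}e_1,\eps2^{-i})$. Let $S$ agree with the $i$-th copy in $D_i$, and with $\R^n\times\{0\}$ outside $\bigcup_iD_i$. It is smooth away from $0$.

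In a ball that meets at most one $D_i$, the set $S$ agrees with one of the copies or with the hyperplane, and Step 3 applies. Suppose that $\bB(x,r)$ meets several $D_i$, and let $i$ be the smallest such index. Then $r\geq2^{-i-3}$. In this ball $S$ differs from the hyperplane by a set of measure at most $C\eps^nr^n$, and it lies within distance $C\eps r$ of the hyperplane. Hence $\gamma(S)\leq C\eps$.

Finally, a bi-Lipschitz parametrization of a neighborhood of $0$ in $S$ would, after restriction and rescaling, contradict \eqref{obstruction} for the $i$-th copy when $i$ is large. This proves (ii).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Adams} D. R. Adams, A note on Riesz potentials, \emph{Duke Math. J.} 42 (1975).
\bibitem{Anderson} M. T. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds, \emph{Invent. Math.} 102 (1990).
\bibitem{Bishop} C. J. Bishop, An $A_1$ weight not comparable with any quasiconformal Jacobian, \emph{Contemp. Math.} 432 (2007).
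\bibitem{BHS} M. Bonk, J. Heinonen and E. Saksman, Logarithmic potentials, quasiconformal flows, and $Q$-curvature, \emph{Duke Math. J.} 142 (2008).
\bibitem{BL} M. Bonk and U. Lang, Bi-Lipschitz parameterization of surfaces, \emph{Math. Ann.} 327 (2003).
\bibitem{BB} J. Bourgain and H. Brezis, New estimates for elliptic equations and Hodge type systems, \emph{J. Eur. Math. Soc.} 9 (2007).
\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu, $H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg--Landau equation, \emph{Publ. Math. IH\'ES} 99 (2004).
\bibitem{CHL} P.-Y. Chan, S. Huang and M.-C. Lee, Manifolds with small curvature concentration, \emph{Ann. PDE} 10 (2024).
\bibitem{CWY} E. Chen, G. Wei and R. Ye, Ricci flow and Gromov almost flat manifolds, arXiv:2203.05107.
\bibitem{CF87} F. Chiarenza and M. Frasca, Morrey spaces and Hardy--Littlewood maximal function, \emph{Rend. Mat. Appl.} 7 (1987).
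\bibitem{CF90} F. Chiarenza and M. Frasca, A remark on a paper by C. Fefferman, \emph{Proc. Amer. Math. Soc.} 108 (1990).
\bibitem{DT} G. David and T. Toro, Reifenberg parameterizations for sets with holes, \emph{Mem. Amer. Math. Soc.} 215 (2012).
\bibitem{Fefferman} C. Fefferman, The uncertainty principle, \emph{Bull. Amer. Math. Soc.} 9 (1983).
\bibitem{Fu} J. H. G. Fu, Bi-Lipschitz rough normal coordinates for surfaces with an $L^1$ curvature condition, \emph{Indiana Univ. Math. J.} 47 (1998).
\bibitem{HK} J. Heinonen and S. Keith, Flat forms, bi-Lipschitz parametrizations, and smoothability of manifolds, \emph{Publ. Math. IH\'ES} 113 (2011).
\bibitem{HS} J. Heinonen and D. Sullivan, On the locally branched Euclidean metric gauge, \emph{Duke Math. J.} 114 (2002).
\bibitem{Helein} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.
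\bibitem{HeSp} F. Hernandez and D. Spector, Fractional integration and optimal estimates for elliptic systems, \emph{Calc. Var. Partial Differential Equations} 63 (2024).
\bibitem{MaRi} D. Martino and T. Rivi\`ere, Construction of harmonic coordinates for weak immersions, preprint, 2025.
\bibitem{MeRi} Y. Meyer and T. Rivi\`ere, A partial regularity result for a class of stationary Yang--Mills fields in high dimension, \emph{Rev. Mat. Iberoamericana} 19 (2003).
\bibitem{MiSi} J. H. Michael and L. M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, \emph{Comm. Pure Appl. Math.} 26 (1973).
\bibitem{MS} S. M\"uller and V. \v{S}ver\'ak, On surfaces of finite total curvature, \emph{J. Differential Geom.} 42 (1995).
\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).
\bibitem{Riviere} T. Rivi\`ere, Interpolation spaces and energy quantization for Yang--Mills fields, \emph{Comm. Anal. Geom.} 10 (2002).
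\bibitem{Semmes} S. Semmes, Chord-arc surfaces with small constant I and II, \emph{Adv. Math.} 85 and 88 (1991).
\bibitem{Sil} S. Sil, Topology and approximation of weak $G$-bundles in the supercritical dimensions, arXiv:2402.06236.
\bibitem{Streets} J. Streets, A concentration-collapse decomposition for $L^2$ flow singularities, arXiv:1311.0961.
\bibitem{TT} T. Tao and G. Tian, A singularity removal theorem for Yang--Mills fields in higher dimensions, \emph{J. Amer. Math. Soc.} 17 (2004).
\bibitem{Taubes} C. H. Taubes, Path-connected Yang--Mills moduli spaces, \emph{J. Differential Geom.} 19 (1984).
\bibitem{Topping} P. Topping, Relating diameter and mean curvature for submanifolds of Euclidean space, \emph{Comment. Math. Helv.} 83 (2008).
\bibitem{Toro94} T. Toro, Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds, \emph{J. Differential Geom.} 39 (1994).
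\bibitem{Toro95} T. Toro, Geometric conditions and existence of bi-Lipschitz parameterizations, \emph{Duke Math. J.} 77 (1995).
\bibitem{Uhlenbeck} K. Uhlenbeck, Connections with $L^p$ bounds on curvature, \emph{Comm. Math. Phys.} 83 (1982).
\end{thebibliography}
\end{document}
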